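# Elliptic representations of p-adic groups: the exchange of Frobenius and the endoscopic element

Claude

*Autonomous unpublished manuscript*

**Introduction**

Throughout, $F$ is a finite extension of $\mathbb Q_p$ and $G$ is a connected semisimple group over $F$. Nothing is assumed about $p$ or about the ramification of $G$.

For $G=SO(2n+1)$ and $p$ large, the elliptic representations of unipotent reduction of $G$ and of its inner form span a space with a basis $\Pi(\lambda,s,h)$. Here $\lambda$ is a unipotent class of $Sp(2n,\mathbb C)$, and $s,h$ are commuting elements of its centralizer. These two elements have different origins: $s$ is the image of a Frobenius element, while $h$ defines an endoscopic group. Waldspurger shows in [W1] that an involution introduced in [MW], which induces Lusztig's Fourier transform on the finite reductive quotients, exchanges $s$ and $h$. He leaves open what becomes of it for tamely ramified parameters.

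For unipotent representations of other split groups, the exchange has been conjectured, and checked in many cases, by Ciubotaru [Ci] and by Aubert, Ciubotaru and Romano [ACR]. These works compute both sides from Lusztig's classification. For a ramified parameter even the statement is unclear, since $h$ centralizes the image of inertia and $s$ only normalizes it.

We prove that the exchange is a general law, valid for every $G$ and in every depth. Lusztig's Fourier transform is replaced by Shintani descent, and Lusztig's parameters by those of Fargues and Scholze [FS].

Let $\breve F$ be the completed maximal unramified extension of $F$, with Frobenius $\sigma$. An element $g$ of a pure inner form of $G$ can be viewed as a commuting pair $(b\sigma,g)$ in $G(\breve F)\rtimes\sigma^{\mathbb Z}$, that is, as a homomorphism from a lattice $\mathbb Ze\oplus\mathbb Z\gamma$. Let $\mathcal X$ be the set of conjugacy classes of such pairs with $g$ strongly regular and elliptic.

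Take another oriented basis $\beta=(u,v)$ of the lattice, with $u=re+a\gamma$ and $r>0$. In this basis, $\mathcal X$ becomes the set of elliptic twisted conjugacy classes in the pure inner forms of $G(E)$, where $E/F$ is unramified of degree $r$. The twisted characters of these groups span a space $Ell_\beta$ of functions on $\mathcal X$. Let $\nu:W_F\to\mathbb Z$ be the degree. Theorem 3.2 says:

(1) the space $Ell_\beta$ does not depend on $\beta$;

(2) it is a direct sum of subspaces $Ell(\varphi,h)$, where $\varphi:W_F\to{}^LG$ is a semisimple parameter and $h\in\hat G$ commutes with $\varphi$; in the basis $\beta$, the elements of $Ell(\varphi,h)$ come from representations whose Fargues–Scholze parameter is
$$w\longmapsto\varphi(w)\,h^{a\nu(w)/r}\qquad(w\in W_E);$$

(3) the functions in $Ell(\varphi,h)$ have endoscopic type $h$.

Thus $SL(2,\mathbb Z)$ acts in the same way on commuting pairs on the two sides of the correspondence. Shintani descent is the passage from the basis $(re-\gamma,e)$ to the basis $(e,\gamma)$. If $s=\varphi(\mathrm{Fr})$, the Frobenius element over $E$ is then $s^rh^{-1}$. When $s^r=1$ it is $h^{-1}$: the endoscopic element has become the Frobenius element. When $h=1$ we get compatibility with unramified base change. Another change of basis sends $(s,h)$ to $(sh,h)$ without extending $F$.

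**Remark.** Fargues–Scholze parameters are semisimple, so the theorem does not see a monodromy operator. It concerns characters on elliptic elements, and it does not give the dimension of $Ell(\varphi,h)$. It therefore does not contain the explicit formulas of [W1], nor the conjecture of [ACR]. The comparison with [W1] is made in 3.3.

The proof is local. We consider bundles with two commuting operators on the covering $Y$ of the Fargues–Fontaine curve, the second operator being allowed poles. The main observation, Lemma 2.2, is that their moduli stack does not depend on the basis. Its cohomology then carries excursion operators for $W_F\times\mathbb Z$, which contain the Fargues–Scholze operators of all the fields $E$ at once.

Several ideas are borrowed. Changing the basis of a commuting pair is the device of Kottwitz [K], and Ngô [N] used shtukas to study base change. Ben-Zvi and Nadler [BN] proposed to explain Lusztig's Fourier transform by the $SL(2,\mathbb Z)$-invariance of iterated traces; see [De] and [R] for finite groups. Excursion operators, and their comparison with Hecke operators, are due to V. Lafforgue [L]; partial Frobenius is interpreted as cyclicity of a trace in [GKRV]. Fu [Fu] and Kazhdan–Varshavsky [KV] used the formula of Hansen–Kaletha–Weinstein [HKW] to detect endoscopic types, for elliptic parameters. Base change of Fargues–Scholze parameters in large prime degree was obtained by Cotner and Feng [CF], by congruences.

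Section 1 gathers the harmonic analysis. Section 2 constructs the action of $W_F\times\mathbb Z$. Section 3 relates the factor $\mathbb Z$ to endoscopy and proves the theorem. The notation is indexed at the end.

## 1. Commuting pairs and their characters

### 1.1 Pairs and frames

Put $\breve G=G(\breve F)$ and $\tilde G=\breve G\rtimes\sigma^{\mathbb Z}$, with its degree map to $\mathbb Z$. Put $\Gamma=\mathbb Ze\oplus\mathbb Z\gamma$, with $\deg e=1$ and $\deg\gamma=0$. A *pair* is a homomorphism $\rho:\Gamma\to\tilde G$ preserving degrees. The group $\breve G$ acts on pairs by conjugation.

A *frame* is a basis $\beta=(u,v)$ of $\Gamma$ with
$$u=re+a\gamma,\qquad v=de+c\gamma,\qquad r>0,\qquad rc-ad=1.$$
Then $\gamma=rv-du$. Every primitive vector of positive degree is the first vector of a frame. Put $\beta_0=(e,\gamma)$. Once a frame is given, $E$ denotes the unramified extension of degree $r$, and we write $x=\rho(u)$, $y=\rho(v)$.

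An element $x$ of degree $r$ defines a class in Kottwitz's set $B(G_E)$. Let $H_x$ be its centralizer in $\breve G$, and $\tilde H_x$ the set of elements of degree $d$ commuting with it. Suppose $x$ is basic. Then $H_x$ is the group of $E$-points of a pure inner form of $G_E$. The set $\tilde H_x$ is either empty or the set of $F$-points of a twisted space under its restriction of scalars. Let $\tilde H_\beta$ be the disjoint union of the $\tilde H_x$, over representatives of the finitely many basic classes. For $\beta_0$ this is the union of the pure inner forms $G_b(F)$.

Call $\rho$ *regular* if $\rho(\gamma)=y^rx^{-d}$ is strongly regular semisimple. Its centralizer $T_\rho$ is then a torus, on which $\rho(e)$ defines an $F$-structure, and the centralizer of $\rho$ is $T_\rho(F)$. We give the maximal pro-$p$ subgroup of $T_\rho(F)$ volume $1$.

Call $\rho$ *elliptic* if it is regular and $T_\rho$ is anisotropic. The Newton cocharacter of $x$ is fixed by $\rho(\Gamma)$, so it is then an $F$-rational cocharacter of $T_\rho$, hence trivial. Thus $x$ is basic. For every frame, the set $\mathcal X$ of classes of elliptic pairs is therefore the set of strongly regular elliptic classes in $\tilde H_\beta$.

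Let $\mathcal H_\beta$ be the space of locally constant, compactly supported measures on $\tilde H_\beta$. The orbital integrals of $f\in\mathcal H_\beta$ form a function $\mathrm{Orb}(f)$ on classes of regular pairs. We give it the value $0$ where $\rho(u)$ is not basic.

### 1.2 Bounded pairs

Call $\rho$ *bounded* if $\rho(\Gamma)$ fixes a point $z$ of the building of $G$ over $\breve F$. In any frame, this means that $x$ is basic and $y^rx^{-d}$ is a compact element of $H_x$. Bounded pairs form an open and closed subset of $\tilde H_\beta$, which contains the elliptic ones.

Given $\rho$ and $z$, let $K=\breve G_{z,t+}$ be a Moy–Prasad subgroup, with $t\ge0$. It is normalized by $\rho(\Gamma)$. By Lang's theorem, every element of $Kx$ is $K$-conjugate to $x$. Put $K^x=K\cap H_x$, and let $\delta^\beta_{\rho,K}$ be the uniform probability measure on $K^xy$. After conjugating $x$ to its representative, we view it in $\mathcal H_\beta$. These measures span the elements of $\mathcal H_\beta$ supported on bounded pairs.

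**Lemma.** *The function $\mathrm{Orb}(\delta^\beta_{\rho,K})$ does not depend on $\beta$.*

*Proof.* We show that its value at a regular pair $\rho'$ is
$$\sum_g\mathrm{vol}\big(T_{\rho'}(F)\cap gKg^{-1}\big)^{-1},$$
summed over the $g\in T_{\rho'}(F)\backslash\breve G/K$ with $g^{-1}\rho'g\equiv\rho$ modulo $K$.

By Lang's theorem, such a coset $gK$ contains an element with $g^{-1}\rho'(u)g=x$, unique modulo $K^x$. So both sides vanish unless $\rho'(u)$ is conjugate to $x$. If $\rho'(u)=x$, the cosets correspond to the $g\in H_x/K^x$ with $g^{-1}\rho'(v)g\in K^xy$. The sum is then the usual expression of the orbital integral. $\square$

### 1.3 Elliptic characters and their parameters

Fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. Write ${}^LG=\hat G\rtimes Q$, with $Q$ a finite quotient of $W_F$.

For a group $W$ mapping to $Q$, let $Exc(W)$ be the excursion algebra. It is commutative. It is generated by symbols $S(I,f,(w_i))$, where $I$ is a finite set, $f$ is a regular function on $\hat G\backslash({}^LG)^I/\hat G$ and $(w_i)\in W^I$, subject to the relations of [L, §10]. A homomorphism $\psi:W\to{}^LG(\Omega)$ over $Q$ gives the character $S(I,f,(w_i))\mapsto f((\psi(w_i)))$. For an algebraically closed field $\Omega\supset\mathbb C$, this is a bijection from $\hat G(\Omega)$-classes of semisimple homomorphisms to $\Omega$-valued characters [L, Proposition 11.7].

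Fargues and Scholze define a homomorphism from $Exc(W_E)$ to the Bernstein center of $H_x$. The parameter of an irreducible representation is the one attached to the resulting character [FS, Chapter IX]. We normalize $\nu:W_F\to\mathbb Z$ so that the character $\xi^{\mathrm{val}}$ of $F^\times$ has parameter $\xi^\nu$.

Let $Ell_\beta(\varphi)$ be the span of the restrictions to $\mathcal X$ of the twisted characters of those irreducible representations of the groups $H_x$ which extend to $\tilde H_x$ and have parameter $\varphi$. Let $Ell_\beta$ be the sum of these spaces.

Call $f\in\mathcal H_\beta$ *cuspidal* if $\mathrm{Orb}(f)$ vanishes outside $\mathcal X$. Restricting such an $f$ to bounded pairs does not change $\mathrm{Orb}(f)$. By Lemma 1.2, the space
$$I_{cusp}=\{\mathrm{Orb}(f):\ f\text{ cuspidal}\}$$
is therefore independent of $\beta$.

We use two known facts. Both rest on the local integrability of twisted characters [Cl].

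(1) If $\mathrm{Orb}(f)=0$, then $f$ is a sum of differences of conjugate measures. This follows from the density theorem of [HL].

(2) The elliptic tempered virtual twisted representations $\tau$ have cuspidal pseudo-coefficients $f_\tau$, with $\Theta_{\tau'}(f_\tau)=\delta_{\tau\tau'}$. The functions $\mathrm{Orb}(f_\tau)$ form a basis of $I_{cusp}$, and on $\mathcal X$ each is a nonzero multiple of $\overline{\Theta_\tau}$. The Bernstein center preserves cuspidality and acts on $\mathrm{Orb}(f_\tau)$ by the infinitesimal character of $\tau$. Only finitely many $\tau$ have vectors fixed by a given compact open subgroup. See [A] and [W2, §§6–7].

**Lemma.** *For every frame, $Exc(W_E)$ acts diagonalizably on $I_{cusp}$. The eigenspace for $\varphi$ is the complex conjugate of $Ell_\beta(\varphi)$. In particular $Ell_\beta$ is independent of $\beta$.*

*Proof.* By (2), the eigenspace is spanned by the $\overline{\Theta_\tau}$ with $\tau$ of parameter $\varphi$. Conversely, let $\Theta$ be the twisted character of an irreducible representation. Then $\Theta(f_\tau)=0$ except for the finitely many $\tau$ with the same infinitesimal character. The difference $\Theta-\sum_\tau\Theta(f_\tau)\Theta_\tau$ kills all cuspidal measures, so it vanishes on $\mathcal X$. $\square$

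We write $Ell$ for this common space. It contains $C_c^\infty(\mathcal X)$, since $I_{cusp}$ does.

### 1.4 Endoscopic types

Let $\rho$ be elliptic. Multiplying $\rho(e)$ by elements of $T_\rho(\breve F)$ defines an action of the finite group $B(T_\rho)=X_*(T_\rho)_{\mathrm{Gal}}$ on the classes of pairs with the same $\rho(\gamma)$. Here Kottwitz's isomorphism is normalized to be the valuation for $\mathbb G_m$. The action is simply transitive on the stable class of $\rho$, taken across all pure inner forms.

For a representation $V$ of $\hat G$ and a function $j$ on $\mathcal X$, put
$$(t_Vj)(\rho)=\sum_{\lambda\in X_*(T_\rho)}\dim V[\lambda]\;j(\lambda\rho).$$
On a stable class, $t_V$ is diagonal in the basis of functions transforming by the characters $\kappa\in\hat T_\rho^{\mathrm{Gal}}$. Its eigenvalues are the numbers $\mathrm{tr}(\kappa|V)$.

Let $h\in\hat G$ be semisimple, with conjugacy class stable under $Q$. We say that $\Theta$ has *type $h$* if only characters $\kappa$ conjugate to $h$ occur in $\bar\Theta$. Representations of ${}^LG$ separate $Q$-stable semisimple classes of $\hat G$. So the condition is equivalent to
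$$t_V\bar\Theta=\mathrm{tr}(h|V)\,\bar\Theta\quad\text{for all representations }V\text{ of }{}^LG.$$
Type $1$ means constant on stable classes.

### 1.5 Restriction to compact subgroups

This paragraph relates changes of frame to Lusztig's Fourier transform. If $\Theta$ is the twisted character of $\pi$, then $\Theta(\delta^\beta_{\rho,K})$ is the trace of $y$ on the $K^x$-invariants of $\pi$.

**Proposition.** *Let $\Theta$ and $\Theta'$ be linear combinations of twisted characters, for frames $\beta$ and $\beta'$, which agree on $\mathcal X$. If $\sum_ic_i\delta^\beta_{\rho_i,K_i}$ is cuspidal, then*
$$\sum_ic_i\,\Theta(\delta^\beta_{\rho_i,K_i})=\sum_ic_i\,\Theta'(\delta^{\beta'}_{\rho_i,K_i}).$$

*Proof.* For cuspidal $f$, Weyl's integration formula reads $\Theta(f)=\int_{\mathcal X}\Theta\,\mathrm{Orb}(f)\,d_\beta\rho$. By Lemma 1.2, it suffices to show that $d_\beta\rho$ is independent of $\beta$. The functions $\mathrm{Orb}(\delta^\beta_{\rho,K})$, for measures supported on elliptic pairs, span $C_c^\infty(\mathcal X)$. They are independent of $\beta$, and each has integral $1$. $\square$

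We write $d\rho$ for this measure. It is invariant under the actions of 1.4. Locally it is a power of $p$ times the Haar measure of $T_\rho(F)$.

Take for $z$ a vertex of the building of $G_b(F)$, with reductive quotient $\mathbf G$ over $\mathbb F_q$, and take $K=\breve G_{z,0+}$. Modulo $K$, the passage from the frame $(re-\gamma,e)$ to $\beta_0$ is Shintani's correspondence between twisted classes of $\mathbf G(\mathbb F_{q^r})$ and classes of $\mathbf G(\mathbb F_q)$. Cuspidal class functions on $\mathbf G(\mathbb F_q)$ inflate to cuspidal measures. So, *after parahoric restriction and cuspidal projection, the change of frame is Shintani descent for $\mathbf G$.*

For split $\mathbf G$ and sufficiently divisible $r$, this descent is Lusztig's Fourier transform on unipotent characters, up to normalizations; see [DM]. We shall not use this fact.

### 1.6 An integrality lemma

**Lemma.** *Let $\pi$ be an irreducible representation of $H=G_b(F)$ whose character is not identically zero on $\mathcal X$. Then $\pi$ contains an admissible invariant lattice over the integers of a finite extension of $\mathbb Q_\ell$.*

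*Proof.* Choose a $\mathbb Z[1/p]$-valued measure $f$, supported on elliptic elements, with $\Theta_\pi(f)\ne0$. Let $J$ be a small pro-$p$ congruence subgroup under which $f$ is bi-invariant. Let $z$ be central in $\mathbb Z_\ell[J\backslash H/J]$.

The measures $z^n*f$ are cuspidal and bi-invariant under $J$. By 1.3(2), their orbital integrals lie in a finite-dimensional space. On that space $\Theta_\pi$ is a finite linear combination of evaluations at points of $\mathcal X$. All values of $\mathrm{Orb}(z^n*f)$ lie in $\mathbb Z_\ell$. Hence $z(\pi)^n\Theta_\pi(f)$ is bounded, and $z(\pi)$ is integral.

The ring $\mathbb Z_\ell[J\backslash H/J]$ is a finite module over its center [DHKM, Theorem 1.1]. Realize $\pi$ over a finite extension of $\mathbb Q_\ell$, with ring of integers $\mathfrak o$. The $\mathfrak o[H]$-module generated by a nonzero vector then has finitely generated $J$-invariants for all small $J$. $\square$

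## 2. Bundles with two commuting operators

### 2.1 Recollections

We work with v-stacks on perfectoid spaces $S$ over $k=\overline{\mathbb F}_q$. Let $Y_S$ be the space of [FS, II.1]. Write $\theta$ for pullback by its Frobenius, applied to bundles or to divisors. The Fargues–Fontaine curve for $E$ is the quotient of the *same* space $Y_S$ by the $r$-th power of Frobenius.

An *operator of degree $n$* on a $G$-bundle $\mathcal E$ over $Y_S$ is an isomorphism $\theta^n\mathcal E\to\mathcal E$. The stack $Bun_E$ of $G$-bundles on the curve for $E$ classifies bundles on $Y_S$ with an operator of degree $r$. The functor $\theta$ is an automorphism of $Bun_E$.

A point of $\mathrm{Spd}\,\breve F$ is a divisor $D$ of degree one on $Y_S$. We have
$$Div^1_E=\mathrm{Spd}\,\breve F/\theta^r=\mathrm{Spd}\,\mathbb C_p/W_E.$$
An element $w\in W_F$ acts on $\mathrm{Spd}\,\mathbb C_p$ above $\theta^{\pm\nu(w)}$, with a sign fixed by conventions. For a finite set $I$, put $B_I=(\mathrm{Spd}\,\mathbb C_p)^I$, the product being over $k$.

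Let $\mathfrak o\ni\sqrt q$ be the ring of integers of a finite extension of $\mathbb Q_\ell$, enlarged when necessary. Our sheaves have coefficients in $\Lambda=\mathfrak o/\ell^n$. We use direct images with compact support for stacks, with base change, as in [GHW] and [HKW, §4]. From [FS] we need the following.

(1) The semistable locus of $Bun_E$ is open and equals $\bigsqcup_{x\text{ basic}}[*/H_x]$. Sheaves on $[*/H_x]$ are smooth representations of $H_x$ (III.4 and V.1).

(2) A representation $V$ of $({}^LG)^I$ gives a Satake sheaf $\mathcal S_V$ on the local Hecke stack over $(Div^1_F)^I$. These sheaves are compatible with maps $I\to J$ and with convolution (Chapter VI). Where the local Hecke stacks for $E$ and $F$ coincide, so do their Satake sheaves.

(3) For any complex $A$ on $Bun_E$, the Hecke transform $T_VA$ lives on $Bun_E\times(Div^1_E)^I$. Its pullback to $Bun_E\times B_I$ comes from a complex on $Bun_E$, which thereby carries an action of $W_E^I$ (IX.2). The excursion operators of this system of functors give the homomorphism to the Bernstein center recalled in 1.3.

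### 2.2 Change of frame

Fix a frame $\beta$. For a point of $B_I$, with divisors $D_i$, put $D=\sum_iD_i$. Let $\mathcal M^\beta_I\to B_I$ be the stack of triples $(\mathcal E,x,y)$, where:

- $\mathcal E$ is a $G$-bundle on $Y_S$;
- $x$ is an operator of degree $r$;
- $y$ is an operator of degree $d$ commuting with $x$, defined outside $\bigcup_n\theta^{rn}D$ and meromorphic along it.

Equivalently, it classifies a point $\mathcal E$ of $Bun_E$ with a modification $\theta^d\mathcal E\dashrightarrow\mathcal E$ at the images of the $D_i$. So it maps to the local Hecke stack for $E$. For $I=\emptyset$ we get the stack $\mathcal M_\emptyset$ of $\Gamma$-equivariant bundles on $Y_S$, which involves no frame.

Let $U_I\subset B_I$ be the open set where $D_i\cap\theta^nD_j=\emptyset$ for all $i,j$ and all $n\ne0$. Over $U_I$ the $\theta^nD$ form a disjoint, locally finite family. The local Hecke stacks for $E$ and $F$ coincide there, both being defined by the completion of $Y_S$ along $D$.

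A *meromorphic bundle* is a $G$-bundle on $Y_S$, morphisms being the isomorphisms defined outside $\bigcup_n\theta^nD$ and meromorphic along it. A *model* is a representative bundle. By Beauville–Laszlo gluing, a model amounts to an arbitrary choice of a lattice along each $\theta^nD$.

Let $\mathcal M_I\to U_I$ be the stack of meromorphic bundles equipped with an action of $\Gamma$ by operators of the prescribed degrees, and with *one* lattice $L$ along $D$.

**Lemma.** *Over $U_I$, taking the lattice of $\mathcal E$ along $D$ is an isomorphism $\mathcal M^\beta_I\simeq\mathcal M_I$. Under it, the map to the local Hecke stack is $L\mapsto(\gamma L,L)$.*

*Proof.* Fix a meromorphic bundle with an action of $\Gamma$. An element $m\in\Gamma$ carries lattices along $\theta^nD$ to lattices along $\theta^{n+\deg m}D$. Given a model $\mathcal E$, let $L(m)$ be the image under $m$ of its lattice along $\theta^{-\deg m}D$. This identifies models with functions $m\mapsto L(m)$, from $\Gamma$ to lattices along $D$, such that
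$$L(m+\gamma)=\gamma L(m).$$

The operator $u$ has no pole if and only if $L(m+u)=L(m)$ for all $m$. The poles of $v$ lie on $\bigcup_n\theta^{rn}D$ if and only if $L(m+v)=L(m)$ whenever $r\nmid\deg m$.

Write $m=iu+jv$. Since $d$ is prime to $r$, we have $r\mid\deg m$ exactly when $r\mid j$. Recall that $\gamma=rv-du$. The three conditions thus say that $L(m)=L_j$ depends only on $j$, that $L_{j+1}=L_j$ for $r\nmid j$, and that $L_{j+r}=\gamma L_j$. For given $L_0=L$ they have exactly one solution,
$$L_j=\gamma^{\lceil j/r\rceil}L.$$
The modification along $D$ is $(L_1,L_0)=(\gamma L,L)$. $\square$

### 2.3 A connectedness lemma

Let $U_I^\circ\subset U_I$ be the open set where, in addition, the $D_i$ are pairwise disjoint.

**Lemma.** *The set $U_I^\circ$ is connected and dense in $B_I$.*

*Proof.* We argue by induction on $|I|$, the cases $|I|\le1$ being trivial. Let $I'$ be $I$ with one element removed. The projection $B_I\to B_{I'}$ is open, being a base change of a profinite torsor followed by a cohomologically smooth map. It maps $U_I^\circ$ onto $U_{I'}^\circ$. Every nonempty open set contains a point of rank one. So it suffices to show that $U_I^\circ$ meets the fibre over a rank one geometric point $S$ of $U_{I'}^\circ$ in a connected dense set.

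Let $R_0=k((t^{1/p^\infty}))$ be the tilt of the completed Lubin–Tate extension of $\breve F$. The fibre $\mathrm{Spd}\,\mathbb C_p\times S$ is the inverse limit of the spaces $\mathrm{Spa}\,R\times S$, over finite extensions $R/R_0$. Each is a perfectoid punctured open disc.

The set to be removed is the inverse image of a closed set of classical points of the bottom disc [FS, II.1]. Its complement is dense at every level, and is connected at the bottom level. A Gauss point centred at the origin has only one preimage at each level, since $R/R_0$ is totally ramified.

The projection from the limit to the bottom level is open and closed. So every nonempty open and closed subset of the complement contains the unique point above this Gauss point. This proves connectedness. $\square$

Consequently, a constant sheaf on $B_I$ has the same sections on every open set containing $U_I^\circ$.

### 2.4 The action of $W_F\times\mathbb Z$

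Put $\mathbf W=W_F\times\mathbb Z$. A frame gives an embedding
$$i_\beta:W_E\to\mathbf W,\qquad w\mapsto\big(w,\,a\nu(w)/r\big),$$
whose image is a normal subgroup.

Let $\mathcal K_\beta(V)$ be the direct image with compact support of $\mathcal S_V$ from the global Hecke stack to $Bun_E\times Bun_E\times(Div^1_E)^I$. It is the kernel of the functor $T_V$. It is also the transform of $\Delta_!\Lambda$ by a Hecke operator of the group $G\times G$. So 2.1(3) makes it a complex on $Bun_E\times Bun_E$ with an action of $W_E^I$. Put
$$(1)\qquad M^\beta_I(V)=H^0_c\big(Bun_E,(\theta^d,1)^*\mathcal K_\beta(V)\big).$$

By base change, the degree zero direct image with compact support of $\mathcal S_V$ along $\mathcal M^\beta_I\to B_I$ is the constant sheaf with value $M^\beta_I(V)$. By Lemma 2.2, its restriction to $U_I$ does not depend on $\beta$. By Lemma 2.3, neither does the module (1). We call it $M_I(V)$.

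A map $\zeta:I\to J$ gives, by 2.1(2), fusion isomorphisms $M_I(V)\simeq M_J(V^\zeta)$, compatible with composition. They can be computed over $U_J$. The uniqueness of the model in Lemma 2.2 shows that they too are independent of $\beta$.

**Proposition.** *The group $\mathbf W^I$ acts on $M_I(V)$, functorially in $V$, and the fusion isomorphisms are $\mathbf W^J$-equivariant. For every frame, the restriction along $i_\beta$ is the action of $W_E^I$ on (1).*

*Proof.* Over $U_I^\circ$ the lattice $L$ is a family $(L_i)$. To $(w,n)\in\mathbf W$ attach $m=\pm(\nu(w)e+n\gamma)$, with the sign of 2.1. Let $(w,n)$, placed at the index $i$, act on $B_I$ by $w$, keep the meromorphic bundle, and make the replacement
$$(D_i,L_i)\longmapsto(\theta^{\deg m}D_i,\ mL_i).$$
This is an action of $\mathbf W^I$ on $\mathcal M_I|_{U_I^\circ}$.

Since $m$ commutes with $\gamma$, it is an isomorphism from $(\gamma L_i,L_i)$ to $(\gamma mL_i,mL_i)$. The map to the local Hecke stack over $(Div^1_F)^I$ is therefore invariant, and $\mathcal S_V$ is equivariant. Taking sections over $U_I^\circ$ gives the action on $M_I(V)$.

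Given $\zeta:I\to J$, apply the same formula to whole blocks $\zeta^{-1}(j)$. It defines an action of $\mathbf W^J$ over the open subset of $U_I$ where divisors from different blocks are disjoint. This subset contains both $U_I^\circ$ and the image of $U_J^\circ$. Restricting to one and then to the other proves equivariance. If $j$ is not in the image of $\zeta$, then $\gamma L_j=L_j$ on the support of the sheaf. The model is then $\Gamma$-invariant along the orbit of $D_j$, and the $j$-th factor only moves the base point, as required.

Finally, an element of $i_\beta(W_E)$ gives $m\in\mathbb Zu$. The model attached to $\beta$ is invariant under $u$, so the replacement leaves $(\mathcal E,x,y)$ unchanged. It is thus the descent datum from $B_I$ to $(Div^1_E)^I$, which defines the action on (1). $\square$

For a representation $V$ over $\mathfrak o$, take the inverse limit of the $M_I(V/\ell^n)$ and extend scalars to $\overline{\mathbb Q}_\ell$. We obtain additive functors of $V$ with the properties of the proposition. If $\hat G^I$ acts trivially on $V$, then $M_I(V)=M_\emptyset\otimes V$. These are the only properties used in [L, §10] to construct excursion operators and prove their relations. Hence
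$$M=\Big(\varprojlim_nH^0_c(\mathcal M_\emptyset,\mathfrak o/\ell^n)\Big)\otimes_{\mathfrak o}\overline{\mathbb Q}_\ell$$
is a module over $Exc(\mathbf W)$.

### 2.5 The class of a measure

Given a frame, the locus in $\mathcal M_\emptyset$ where $(\mathcal E,x)$ is semistable is the open substack $\bigsqcup_x[\tilde H_x/H_x]$. Its $H^0_c$ is the module of coinvariants of the locally constant, compactly supported $\Lambda$-valued measures on $\tilde H_\beta$ (compare [HKW, §4]). Extension by zero gives a linear map
$$cl_\beta:\mathcal H_\beta\to M.$$
By 1.3(1), $cl_\beta(f)$ depends only on $\mathrm{Orb}(f)$.

**Proposition.** *(i) For $z\in Exc(W_E)$ we have $i_\beta(z)\,cl_\beta(f)=cl_\beta(z*f)$.*

*(ii) The class $cl_\beta(\delta^\beta_{\rho,K})$ does not depend on $\beta$.*

*Proof.* (i) We may assume that $z$ is given by excursion data over $\mathfrak o$, and work modulo $\ell^n$. These data, applied to the kernels $\mathcal K_\beta(V)$, define an endomorphism of $\Delta_!\Lambda$. By Proposition 2.4, it induces $i_\beta(z)$ on $M_\emptyset$.

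On $[*/H_x]^2$, the sheaf $\Delta_!\Lambda$ is the bimodule $C_c^\infty(H_x,\Lambda)$. An endomorphism of this bimodule is convolution by an element of the Bernstein center. That element is determined by its action on representations, which is the Fargues–Scholze operator because $\mathcal K_\beta(V)$ is the kernel of $T_V$. Pull back by $(\theta^d,1)$. We obtain convolution by $z$ on $C_c^\infty(\tilde H_x,\Lambda)$, and (i) follows.

(ii) Let $\mathcal V$ be the stack of continuous families of pairs congruent to $\rho$ modulo $K$, up to conjugation by continuous families in $K$. Such a family makes the trivial bundle on $Y_S$ equivariant under $\Gamma$. This gives a map $\mathcal V\to\mathcal M_\emptyset$, defined without a frame.

Lang's theorem holds for continuous families, by successive approximation in the discrete quotients of $K$. So for every frame $\mathcal V=[K^xy/K^x]$, and the map to $\mathcal M_\emptyset$ is étale. As $K^xy$ is profinite and $K^x$ is a pro-$p$ group, the canonical map $H^0_c(\mathcal V,\Lambda)\to H^0(\mathcal V,\Lambda)$ is bijective. The constant function $1$ corresponds to the uniform probability measure. Its image in $H^0_c(\mathcal M_\emptyset,\Lambda)$ is thus $cl_\beta(\delta^\beta_{\rho,K})$, whatever the frame. $\square$

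By (ii) and Lemma 1.2, all frames define the same map $cl:I_{cusp}\to M$.

### 2.6 Orbital integrals of a class

Regard $\mathcal M_\emptyset$ as the stack of points of $Bun_F$ with an automorphism $\gamma$. Global functions on the Fargues–Fontaine curve are continuous maps to $F$. So the characteristic polynomial of $\gamma$ defines a map
$$\chi:\mathcal M_\emptyset\to\underline{(G/\!/G)(F)}.$$

Let $C$ be a compact open set of strongly regular elliptic values, and $\mathcal X_C\subset\mathcal X$ its inverse image. An automorphism of an unstable bundle preserves the Harder–Narasimhan reduction, so its characteristic polynomial comes from a proper Levi subgroup. Hence the open and closed substack $\chi^{-1}(C)$ lies in the semistable locus.

Locally on $\mathcal X_C$, this substack is the product of an open subset of $T_\rho(F)$ with $[*/T_\rho(F)]$. Orbital integrals therefore identify its $H^0_c$ with $C^\infty(\mathcal X_C,\Lambda)$, which is a direct factor of $H^0_c(\mathcal M_\emptyset,\Lambda)$.

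Projecting to these factors and passing to the limit, we attach to every $m\in M$ an $\ell$-adically continuous function $\mathrm{Orb}(m)$ on $\mathcal X$. It satisfies
$$(1)\qquad\mathrm{Orb}(cl(j))=j\qquad(j\in I_{cusp}).$$
In particular $cl$ is injective on $I_{cusp}$.

## 3. Endoscopy; the exchange

### 3.1 The operators attached to the factor $\mathbb Z$

A homomorphism $\mathbf W\to{}^LG$ over $Q$ is a couple $(\varphi,h)$, where $h\in\hat G$ commutes with $\varphi:W_F\to{}^LG$.

Let $V$ be an irreducible representation of ${}^LG$. Let $S_V\in Exc(\mathbf W)$ be the operator defined by $I=\{1,2\}$, the representation $V\boxtimes V^*$, coevaluation, evaluation, and the generator of $\mathbb Z$ placed at the index $1$. Its value at $(\varphi,h)$ is $\mathrm{tr}(h|V)$.

Let $z_G\in Z(\hat G)$ be the value at $-1$ of the sum of the positive coroots of $\hat G$. It acts on $V$ by a sign $(-1)^{|V|}$. Write $V^1=V$ and $V^{-1}=V^*$.

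**Proposition.** *There are $\epsilon\in\{0,1\}$ and $\eta\in\{\pm1\}$, independent of $G$ and $V$, such that for all $m\in M$*
$$\mathrm{Orb}(S_Vm)=(-1)^{\epsilon|V|}\,t_{V^\eta}\,\mathrm{Orb}(m).$$

The constants record conventions: the direction of modifications and of Frobenius, and the sign in the commutativity constraint of the Satake category. None of these depends on $G$. We determine the constants in 3.2. In the proof, $\pm$ means $1$ or $(-1)^{|V|}$, and $V'$ means $V$ or $V^*$, each time according to such a convention.

*Proof.* We use the frame $\beta_0$ and a lattice in $V$.

*Step 1: traces of kernels.* Work over $\mathrm{Spd}\,\mathbb C_p$, in the 2-category whose morphisms $X\to X'$ are complexes on $X\times X'$ ([FS, IV.2], [HM]). For an endomorphism $\mathcal K$ of $X$, put $\mathrm{Tr}(\mathcal K)=H^0_c(X,\Delta^*\mathcal K)$. Thus $\mathrm{Tr}(1_{Bun_F})=H^0_c(\mathcal M_\emptyset,\Lambda)$.

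Base change gives a cyclicity isomorphism $\mathrm{Tr}(\mathcal K\mathcal K')\simeq\mathrm{Tr}(\mathcal K'\mathcal K)$. A morphism $A:X\to X'$ with right adjoint $A^R$ gives a map
$$[A]:\mathrm{Tr}(1_X)\to\mathrm{Tr}(A^RA)\simeq\mathrm{Tr}(AA^R)\to\mathrm{Tr}(1_{X'}).$$
Formally, $[AA']=[A][A']$; see [PS]. We claim that
$$(1)\qquad S_V=\pm[T_{V'}].$$

Let $\mathcal N\to B_{\{1,2\}}$ classify diagrams $\mathcal E\dashrightarrow\mathcal E'\dashrightarrow\mathcal E$ in $Bun_F$. The first modification is at $D_2$ and bounded by $V^*$; the second is at $D_1$ and bounded by $V$. Let $\mathcal S$ be the tensor product of the two Satake sheaves.

Composing the modifications, starting from $\mathcal E$ or from $\mathcal E'$, gives two proper maps $q,q':\mathcal N\to\mathcal M^{\beta_0}_{\{1,2\}}$. Since fusion is convolution, both $q_*\mathcal S$ and $q'_*\mathcal S$ are $\mathcal S_{V\boxtimes V^*}$. Comparing the two gives an automorphism of the constant sheaf $M_{\{1,2\}}(V\boxtimes V^*)$ on $B_{\{1,2\}}$.

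Over $U^\circ_{\{1,2\}}$, if $\mathcal E$ has lattices $(L_1,L_2)$, then $\mathcal E'$ has lattices $(\gamma L_1,L_2)$. So this automorphism is $\pm$ the action of $\gamma$ at the index $1$. At a point of the diagonal, it is the cyclicity isomorphism between $\mathrm{Tr}(T_VT_{V^*})$ and $\mathrm{Tr}(T_{V^*}T_V)$. There, coevaluation and evaluation are, up to $\pm$, the unit and counit of the adjunction between these two Hecke operators. This proves (1).

*Step 2: locality.* We claim that

(2) $S_V$ commutes with multiplication by locally constant functions of $\chi$.

Over a point of the diagonal, put $Z=q^{-1}(\mathcal M_\emptyset)$ and $Z'=q'^{-1}(\mathcal M_\emptyset)$. These are closed in $\mathcal N$. The unit is adjoint to a map $\Lambda_Z\to\mathcal S$, and the counit factors through $q'_*(\mathcal S|_{Z'})$. So the operator (1) is a composite
$$H^0_c(\mathcal M_\emptyset,\Lambda)\to H^0_c(Z,\Lambda)\to H^0_c(Z',\mathcal S)\to H^0_c(\mathcal M_\emptyset,\Lambda).$$

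The middle arrow comes from $\Lambda_Z\to\mathcal S|_{Z'}$, which by adjunction factors through $\Lambda_{Z\cap Z'}$. On $Z\cap Z'$, the automorphisms of $\mathcal E$ and $\mathcal E'$ are conjugate away from the divisor, so $\chi q=\chi q'$. This proves (2).

By (2) and continuity, it suffices to prove the proposition for $m=cl_{\beta_0}(f)$, with $f$ supported over a set $C$ as in 2.6. The class $S_Vm$ then lies in the same direct factor as $m$.

*Step 3: characters.* A universally locally acyclic complex $A$ on $Bun_F$, viewed as a morphism from $Bun_F$ to the point, has a right adjoint ([FS, IV.2], [HKW, §4]). Its restriction $A_b$ to a basic stratum is admissible. For $f$ a measure on $G_b(F)$,
$$(3)\qquad[A](cl_{\beta_0}f)=\mathrm{tr}(f\,|\,A_b^\vee).$$
Indeed, $cl_{\beta_0}$ is $[j_{b!}]$, where $j_b$ is the open immersion of the stratum, and $[A][j_{b!}]=[A_b]$. On $[*/G_b(F)]$, the unit sends $f$ to the finite rank operator by which it acts on $A_b^\vee$, and the counit is the trace.

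We now use the formula of [HKW, §6, in particular Theorem 6.5.2]; see also [KV, §4]. It says that, for an irreducible representation $\pi$ of $G_b(F)$, the virtual character of $T_V(j_{b*}\pi)$ on the basic strata equals $(-1)^{|V|}t_{V'}\Theta_\pi$ on $\mathcal X$.

Let $\pi$ be integral. Take for $A$ the direct image under $j_b$ of a lattice in $\pi^\vee$, reduced modulo $\ell^n$. This complex and its Hecke transforms are universally locally acyclic [FS, V.7 and IX.2]. The composite $AT_{V'}$ is such a Hecke transform of $A$. Apply (1), the rule $[A][T_{V'}]=[AT_{V'}]$ and (3), and let $n$ grow. Since $t_V$ and $t_{V^*}$ are transposes for $d\rho$, we get
$$\int_{\mathcal X}g\,\Theta_\pi\,d\rho=0,\qquad\text{where }g=\mathrm{Orb}(S_Vm)-(-1)^{\epsilon|V|}t_{V^\eta}\mathrm{Orb}(m),$$
with $\epsilon,\eta$ fixed by the conventions. The integral is taken $\ell$-adically: $g$ is continuous and supported on $\mathcal X_C$, and $d\rho$ has values in $\mathbb Z[1/p]$.

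By 1.3 and Lemma 1.6, every element of $C_c^\infty(\mathcal X)$ is a linear combination of such $\Theta_\pi$. So $g$ has integral zero on every compact open set. Every point has arbitrarily small neighbourhoods whose volume is a power of $p$, hence an $\ell$-adic unit. Therefore $g=0$. $\square$

### 3.2 The theorem

Let $\Psi$ be the set of couples $(\varphi,h)$, where $\varphi:W_F\to{}^LG$ is a semisimple parameter and $h\in\hat G$ is a semisimple element commuting with it. For a frame $\beta$ put
$$\varphi_\beta(w)=\varphi(w)\,h^{a\nu(w)/r}\qquad(w\in W_E).$$
This is the restriction of $(\varphi,h)$ along $i_\beta$. It is semisimple, because the image of $i_\beta$ is normal.

Call two couples *equivalent* if their parameters $\varphi_\beta$ are conjugate for every $\beta$. Put
$$Ell(\varphi,h)=\bigcap_\beta Ell_\beta(\varphi_\beta).$$

**Theorem.** *Let $G$ be any connected semisimple group over $F$.*

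*(i) We have $Ell=\bigoplus Ell(\varphi,h)$, summed over the equivalence classes in $\Psi$. For every frame $\beta$ and every parameter $\varphi'$ of $W_E$, the space $Ell_\beta(\varphi')$ is the sum of the terms for which $\varphi_\beta$ is conjugate to $\varphi'$.*

*(ii) Every element of $Ell(\varphi,h)$ has type $h$.*

*Proof.* Identify $I_{cusp}$ with its image in $M$, by 2.6(1). By Proposition 2.5, it is stable under each subalgebra $\mathcal A_\beta=i_\beta(Exc(W_E))$ of $Exc(\mathbf W)$, and the action is that of Lemma 1.3. So these diagonalizable actions commute. For (i), we must show that $I_{cusp}$ is spanned by joint eigenvectors, and that each joint eigenvalue comes from an element of $\Psi$.

Let $m\ne0$ be an eigenvector for $\mathcal A_{\beta_0}$, with parameter $\varphi$. Put $R=Exc(\mathbf W)/\mathrm{Ann}(m)$. Let $Z_m$ be the closed subscheme of the centralizer of $\varphi$ in $\hat G$ formed by the $h$ such that the character of $(\varphi,h)$ kills $\mathrm{Ann}(m)$.

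A character of $R$ with values in an algebraically closed field comes from a semisimple homomorphism of $\mathbf W$. Its restriction to the normal subgroup $W_F$ is semisimple, hence conjugate to $\varphi$. Thus $Z_m\to\mathrm{Spec}\,R$ is surjective. As $Z_m$ is noetherian, $R$ has only finitely many idempotents.

The image in $R$ of each $\mathcal A_\beta$ is spanned by idempotents. Together, these images therefore generate a finite product of copies of $\mathbb C$. So $m$ is a finite sum of joint eigenvectors lying in $I_{cusp}$.

Suppose now that $m$ is a joint eigenvector. The nonempty scheme $Z_m$ has a complex point. The corresponding character of $R$ comes from some $(\varphi,h)\in\Psi$. Then $\mathcal A_\beta$ acts on $m$ through $\varphi_\beta$ for every $\beta$. By Lemma 1.3, this proves (i).

Let $(\varphi,h')$ define any character of $R$ with values in an algebraically closed field. Choose $w$ with $\nu(w)=1$. For every $r>0$, the element $(w^r,1)$ lies in the image of $i_\beta$, for a frame with $u=re+\gamma$. Hence
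$$\mathrm{tr}\big(\varphi(w)^rh'\,|\,V\big)=\mathrm{tr}\big(\varphi(w)^rh\,|\,V\big)\qquad(r>0).$$
By the Cayley–Hamilton theorem, the identity of $V$ is a linear combination of positive powers of $\varphi(w)$. So $\mathrm{tr}(h'|V)=\mathrm{tr}(h|V)$.

It follows that $S_V-\mathrm{tr}(h|V)$ lies in every prime ideal of $R$, and is nilpotent. Apply Proposition 3.1. Since $t_V$ is diagonalizable on each stable class, $\mathrm{Orb}(m)$ is an eigenvector of the operators $t_V$. We obtain:

(1) the elements of $Ell(\varphi,h)$ have type $(z_G^\epsilon h)^\eta$.

It remains to show that $\epsilon=0$ and $\eta=1$. These constants do not depend on $G$, so take $G=PGL(4)$, for which $z_G=-1$. Let $\kappa_G:\tilde G\to\mathbb Z/4$ be the valuation of the determinant, extended by $\kappa_G(\sigma)=0$. For a fourth root of unity $\xi$, put
$$\Theta_\xi(\rho)=\xi^{-\kappa_G(\rho(e))}.$$
This function has type $\xi$, viewed as a central element of $SL(4,\mathbb C)$.

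For inner forms of general linear groups, the Fargues–Scholze parameters are the usual semisimple ones [HKW, Theorem 1.0.3]. In the frame $\beta_0$, the function $\Theta_\xi$ is a multiple of the trivial character on each inner form. Its parameter is thus the parameter $\varphi_1$ of the trivial representation. In the frame $(e+\gamma,\gamma)$, it equals $\xi^{-\kappa_G(x)}\xi^{\kappa_G(y)}$, so its parameter is $\varphi_1\xi^\nu$.

Take a nonzero component of $\Theta_\xi$, in some $Ell(\varphi_1,h)$. By (1), $(z_G^\epsilon h)^\eta=\xi$, so $h$ is central. By (i), $\varphi_1h^\nu$ is conjugate to $\varphi_1\xi^\nu$. The Frobenius eigenvalues of $\varphi_1$ are positive, so $h=\xi$. Therefore $((-1)^\epsilon\xi)^\eta=\xi$ for all $\xi$. Taking $\xi=1$ gives $\epsilon=0$, and then taking $\xi=\sqrt{-1}$ gives $\eta=1$. $\square$

### 3.3 The exchange

Fix $\mathrm{Fr}\in W_F$ with $\nu(\mathrm{Fr})=1$. Let $\Theta$ be a linear combination of characters of irreducible representations of the groups $G_b(F)$, all with parameter $\varphi$, restricted to $\mathcal X$. By Theorem 3.2, it is a sum of functions of the same kind, each having a type. Suppose that $\Theta$ has type $\kappa$, and put $s=\varphi(\mathrm{Fr})$.

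**Corollary.** *Let $h$ run over the conjugates of $\kappa$ which commute with $\varphi$.*

*(i) For every $r\ge1$, the function $\Theta$ is the Shintani descent of a linear combination of twisted characters of irreducible representations of pure inner forms of $G(E)$, whose parameters agree with $\varphi$ on inertia and send $\mathrm{Fr}^r$ to one of the elements $s^rh^{-1}$. If $\Theta$ is constant on stable classes, they all have parameter $\varphi|_{W_E}$.*

*(ii) The function $(b\sigma,g)\mapsto\Theta(g^{-1}b\sigma,g)$ is a linear combination of characters of irreducible representations of the groups $G_b(F)$, whose parameters are among the $\varphi\,h^\nu$.*

*Proof.* By Theorem 3.2, $\Theta$ is a sum of elements of spaces $Ell(\varphi,h)$ with $h$ as stated. Use the frame $(re-\gamma,e)$ for (i), and the frame $(e+\gamma,\gamma)$ for (ii). $\square$

In (i), let $\iota$ be the restriction of $\varphi$ to inertia. Over $E$, the Frobenius element is $s'=s^rh^{-1}$. The element $h'=s$ commutes with $s'$ and intertwines the parameter over $E$ with its Galois conjugate. So it lies in the twisted centralizer, where twisted endoscopy takes its elements. In these terms, Shintani descent is
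$$(\iota,s',h')\longmapsto(\iota,\ h',\ h'^{\,r}s'^{-1}).$$
When $h'^{\,r}=1$, it is $(\iota,s',h')\mapsto(\iota,h',s'^{-1})$. This is the form the exchange takes for ramified parameters. It goes from twisted characters to ordinary ones, because on each side exactly one of the two elements must act on $\iota$ as Frobenius does.

**Remark.** Let $G=SO(2n+1)$. The Fargues–Scholze parameters are then the semisimplifications of the classical ones; see [P], [SW]. For an elliptic triple $(\lambda,s,h)$ of [W1], inertia acts trivially and $s^2=h^2=1$. Frobenius maps to $s\,d_\lambda$, where $d_\lambda$ is the image of $\mathrm{diag}(q^{1/2},q^{-1/2})$ under the homomorphism from $SL(2,\mathbb C)$ attached to $\lambda$.

For even $r$, the couple $(s\,d_\lambda,\ h)$ over $F$ corresponds to the couple $(h\,d_\lambda^{\,r},\ s\,d_\lambda)$ over $E$. Their compact parts are $(s,h)$ and $(h,s)$. This is the exchange found in [W1], and by 1.5 it is accompanied by Lusztig's Fourier transform on the reductive quotients. Our types incorporate the sign which [W1] places on the non-split form.

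**Index of notation**

$B_I$ 2.1; $Bun_E$ 2.1; $\beta$, $\beta_0$ 1.1; $cl$, $cl_\beta$ 2.5; $\chi$ 2.6; $\delta^\beta_{\rho,K}$ 1.2; $d\rho$ 1.5; $Ell$, $Ell_\beta(\varphi)$ 1.3; $Ell(\varphi,h)$ 3.2; $Exc(W)$ 1.3; $\varphi_\beta$ 3.2; $\breve G$, $\tilde G$, $\Gamma$ 1.1; $H_x$, $\tilde H_\beta$, $\mathcal H_\beta$ 1.1; $I_{cusp}$ 1.3; $i_\beta$ 2.4; $\mathcal K_\beta(V)$ 2.4; $\mathcal M_I$, $\mathcal M^\beta_I$ 2.2; $M$, $M_I(V)$ 2.4; $\nu$ 1.3; $\mathrm{Orb}$ 1.1 and 2.6; $S_V$ 3.1; $\mathcal S_V$, $T_V$ 2.1; $T_\rho$ 1.1; $t_V$ 1.4; $\theta$ 2.1; $U_I$ 2.2; $U_I^\circ$ 2.3; $\mathbf W$ 2.4; $\mathcal X$ 1.1.
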